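# Almost all trees are graceful

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every sufficiently large tree in which a fixed positive proportion of the vertices are adjacent to leaves is graceful. No bound on the degrees is needed. Consequently, a uniformly random labelled tree is graceful with high probability, and every tree with $n$ edges has an injective labelling from $\{0,\dots,n+o(n)\}$ with distinct edge differences.

## 1. Introduction

A tree $T$ with $n$ edges is *graceful* if there is a bijection $\phi:V(T)\to\{0,\dots,n\}$ whose edge differences $|\phi(u)-\phi(v)|$ are $1,\dots,n$. The Graceful Tree Conjecture [11] asserts that every tree is graceful. It is known for various special families [3]. The best general results are approximate.

- Adamaszek, Allen, Grosu and Hladký [1] proved that the labels $0,\dots,(1+\varepsilon)n$ suffice for an injective labelling with distinct differences, provided that $n$ is large and $\Delta(T)\le c_\varepsilon n/\log n$.
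- Letzter, Pokrovskiy and Williams [6] proved that every tree has a bijective labelling with $(1-o(1))n$ distinct differences. Both [1] and [6] pose the problem of removing the degree condition from [1].
- For arbitrary trees, van Bussel [2] obtained distinct differences with labels at most $2n-\operatorname{diam}(T)$, and asked whether $(2-c)n$ suffices. Okechukwu [10] showed that $T$ lies in a graceful tree with at most $2n-\operatorname{diam}(T)$ edges.

We prove an exact result. A *support vertex* is a vertex adjacent to a leaf.

**Theorem 1.** *For every $\varepsilon>0$ there is $n_0$ such that every tree with $n\ge n_0$ edges and at least $\varepsilon n$ support vertices is graceful.*

**Corollary 2.** *Fix $\varepsilon\in(0,1)$ and let $n$ be large.*

1. *Every $n$-edge tree with at least $\varepsilon n$ vertices of degree at least $3$ is graceful.*
2. *A uniformly random labelled $n$-edge tree is graceful with probability $1-e^{-\Omega(n)}$.*
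3. *Every $n$-edge tree lies in a graceful tree with at most $(1+\varepsilon)n$ edges. In particular, it has an injective labelling from $\{0,\dots,\lfloor(1+\varepsilon)n\rfloor\}$ with distinct differences.*

*Proof.* (1) Delete all leaves. The remaining tree has fewer vertices of degree at least $3$ than leaves, and its leaves are support vertices of $T$. So $T$ has at least $\varepsilon n/2$ support vertices.

(2) The vertices of degree $3$ are the symbols occurring exactly twice in the Prüfer code. Their number has mean $(1/(2e)+o(1))n$. Apply McDiarmid's inequality and (1).

(3) Attach new leaves to $\lfloor\varepsilon n\rfloor$ distinct vertices. ∎

Part (3) removes the degree condition from [1], and it implies the theorem of [6], as observed there. Part (2) removes the extra labels for almost all trees. The conjecture remains open for trees with $o(n)$ support vertices, and we give no explicit $n_0$.

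**Method.** We first use all the largest differences on a small part of the tree, by a variant of Rosa's zigzag labelling [11]. Most other adjacent vertices receive nearly mirror-image labels, as in [1]. As in [6], the vertices of very large degree are kept together and the rest of the tree is cut into bounded pieces. Displacing some pendant edges lengthens other edges, which lets a further set of leaves be placed freely. This yields an exact fractional solution. We round it and finish with Montgomery's distributive absorption [7], which was applied to related rainbow problems in [8, 9].

## 2. Tools

We argue along a sequence with $n\to\infty$ and pass to subsequences freely. Constants implied in $O(n)$, $O(1/n)$ and $\Omega(n)$ may depend on all fixed parameters. In Sections 5–8, when a small parameter is displayed, as in $O(\lambda n)$, the constant depends at most on $\varepsilon$.

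A *fractional matching* in a hypergraph is a nonnegative edge weighting $t$ in which every vertex has *load* (total incident weight) at most $1$. Write $|t|$ for the total weight. The *codegree* of two vertices is the total weight of the edges containing both.

**Kahn's theorem** [4]. *For all $k$ and $\kappa>0$ there is $\eta>0$ with the following property. If a hypergraph with edges of size at most $k$ has a fractional matching $t$ with all codegrees below $\eta$, then it has a matching of size at least $(1-\kappa)|t|$.*

**Montgomery's template** [7, Lemma 10.7]. *For large $h$ there is a bipartite graph of maximum degree at most $100$ with classes $\mathcal X$ and $Y_0\sqcup Z_0$, where $|\mathcal X|=3h$ and $|Y_0|=|Z_0|=2h$, such that $\mathcal X$ can be matched onto $Y_0\cup Z'$ for every $h$-set $Z'\subseteq Z_0$.*

Given $0\le s\le h$, keep $h$ vertices of $Z_0$ as a set $Z$, add $s$ others to $Y_0$ to form $Y$, and delete the rest. In the resulting *$(h,s)$-template*, deleting any $s$ vertices of $Z$ leaves a graph with a perfect matching.

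Vertices of linear degree in the tree will cause large codegrees. Kahn and Kayll [5] treat large codegrees in general. We prove the version we need directly.

**Lemma 3.** *Fix $k$. Let $t$ be a fractional matching in a hypergraph with $O(n)$ vertices and nonempty edges of size at most $k$. Let $A,C$ be disjoint vertex sets. Suppose all codegrees are uniformly $o(1)$, except possibly those between $A$ and $C$. Then there is a matching of size at least $|t|-o(n)$.*

*Proof.* Fix a small $\kappa>0$. It suffices to obtain size $|t|-O(\kappa n)$, with constant independent of $\kappa$, along a further subsequence of any given subsequence.

The codegrees sum to $O(n)$. Passing to a subsequence, we find a constant $\eta>0$ and $\eta_n\to0$ such that the codegrees in $[\eta_n,\eta)$ sum to at most $\kappa n$. Delete the edges containing such a pair. The pairs of original codegree at least $\eta$ form a bipartite graph $G$ of maximum degree at most $D=k/\eta$. All other codegrees are now $o(1)$.

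*Local rounding.* There is $r=r(D,\kappa)\ge2$ such that every fractional matching $\omega$ of $G$ admits a random matching $F$ with
$$\omega(e)-\kappa^2/D\le \mathbb P(e\in F)\le\omega(e),$$
whose restrictions to the edges meeting vertex sets at pairwise distance more than $r$ are independent.

To see this, replace each $e$ by $\lfloor2^s\omega(e)\rfloor$ parallel edges, with $s$ large, and repeat the following $s$ times. At each vertex, pair up the current edges by a fixed rule, leaving at most one unpaired. The pairings arrange the edges into chains and even cycles. Delete each edge independently with a small probability, and then delete all remaining chains and cycles longer than a large constant. In each surviving chain or cycle, keep one of its two alternating classes, chosen by a fair coin.

Each round halves the degree bound, which is initially $2^s$. It keeps each edge with conditional probability at most $1/2$ and arbitrarily close to $1/2$. All decisions depend only on choices within bounded distance. This proves the assertion.

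*Reweighting.* Delete the hyperedges containing two vertices at $G$-distance between $2$ and $r$. This costs weight $o(n)$. Each remaining hyperedge splits into *atoms*: the edges of $G$ inside it, and its other vertices taken singly. Its atoms are at pairwise distance more than $r$. Let $t(a)$ be the weight of the hyperedges having $a$ as an atom. On the edges of $G$ this is a fractional matching, which we round to $F$ as above.

The edges of $F$ and the unmatched vertices partition the vertex set. The probability $q(a)$ that $a$ is a part satisfies $q(a)\ge t(a)-\kappa^2/D$, for single vertices as well as pairs. Delete the hyperedges having an atom with $t(a)<\kappa/D$, at cost $O(\kappa n)$. The atoms still in use satisfy $q(a)\ge(1-\kappa)t(a)\ge(1-\kappa)\kappa/D$.

Form a hypergraph on the parts. Retain a hyperedge $e$ if all its atoms are parts, and give it weight $t(e)/\prod_a q(a)$, the product being over its atoms. This preserves expected weights. The new loads are bounded and the new codegrees are $o(1)$.

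Conditional on $a$ being a part, its load has mean at most $1/(1-\kappa)$ and variance $o(1)$. Indeed, two hyperedges through $a$ are retained independently unless their other atoms come within distance $r$. For a fixed first hyperedge, the second ones for which this happens have total weight $o(1)$. So deleting all hyperedges through parts of load above $1+3\kappa$ costs $o(n)$ in expectation. Fix an outcome with at least the expected remaining weight, divide by $1+3\kappa$, and apply Kahn's theorem. ∎

## 3. Distributing leaves fractionally

In the next lemma, $\pi$ describes the labels of some support vertices. The functions $\alpha$ and $\beta$ describe the labels and differences left for their leaves.

**Lemma 4.** *There is an absolute constant $\rho>0$ such that the following holds with $\gamma=\rho^3$. Fix $\theta,\delta_0\in(0,1)$, let $N$ be large, and let $M=(1+\delta)N$ with $\delta_0\le\delta\le\gamma$. Let $A\subseteq[0,M]$ and $C\subseteq[1,N]$ be sets of integers with $|C|\ge(1-\gamma)N$. Let $\pi,\alpha:A\to[0,1]$ and $\beta:C\to[0,1]$ have equal sums. Suppose that:*

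- *(a) $\pi\le(1+\gamma)\theta$, $\alpha\ge(1-\gamma)\theta$, and $\beta(c)\ge(2(1-c/N)-\gamma)\theta$;*
- *(b) every integer interval $I\subseteq[0,M]$ with $|I|\ge\delta N/4$ has $|I\cap A|\ge(1-\gamma)|I|$, and also $\sum_{p\in I\cap A}\pi(p)\ge(1-\gamma)\theta|I|$ if $I\subseteq[0,N]$;*
- *(c) $\sum_{c\ge(1-x)N}\beta(c)\le(x+\gamma)x\theta N$ for $\delta\le x\le1$.*

*Call $(p,\ell)\in A^2$ admissible if its colour $|p-\ell|$ lies in $C$. Then there are weights $W\ge0$ on the admissible pairs with*
$$\sum_\ell W(p,\ell)=\pi(p),\qquad \sum_pW(p,\ell)=\alpha(\ell),\qquad\sum_{|p-\ell|=c}W(p,\ell)=\beta(c),$$
*and $W(p,\ell)=O_{\theta,\delta_0}(\pi(p)/N)$.*

*Proof.* Unmarked implied constants in this proof are absolute. We call $p$ the row and $\ell$ the column of a pair. Let $P=\{p\in A:\pi(p)\ge(1-\rho)\theta\}$. By (a) and (b), $P$ omits at most a $2\rho^2$ fraction of any interval in $[0,N]$ of size at least $\delta N/4$. Thus each of $P,A,C$ omits $O(\rho^2N)$ integers of $[0,M]$.

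*Step 1: irregular rows and columns.* For $p\in A\setminus P$, spread weight $\pi(p)$ evenly over the admissible $(p,\ell)$ with $\ell\in[0.4N,0.6N]$. For $\ell\in A$, spread $\alpha(\ell)-(1-\gamma)\theta$ evenly over the admissible $(p,\ell)$ with $p\in P\cap[0.4N,0.6N]$.

Each amount is spread over at least $N/10$ pairs, and the amounts total $O(\rho^2\theta N)$. So, apart from its own amount, each row, column and colour receives $O(\rho^2\theta)$. Colours above $0.7N$ receive nothing.

*Step 2: uniform weight.* Call an admissible pair *good* if $p\in P$ and $|p-\ell|\le(1-\rho)N$. Add $(1-\rho)\theta/N$ to every good pair. Every row in $P$ and every column gains $(1+O(\rho))\theta$. A colour $c\le(1-\rho)N$ gains $2(1-\rho)\theta(1-c/N)$, with an error between $-O(\rho^2\theta)$ and $3\gamma\theta$.

Let $\beta'(c)$ be $\beta(c)$ minus the weight now on colour $c$. For $c\le(1-\rho)N$,
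$$\beta'(c)\ge(2\rho(1-c/N)-4\gamma)\theta-O(\rho^2\theta)\mathbf 1_{c\le0.7N}\ge0.$$
For larger $c$ we have $\beta'(c)=\beta(c)\ge0$. Moreover,
$$\sum_{c\ge(1-x)N}\beta'(c)=O(\rho x\theta N)\qquad(\delta\le x\le1).\tag{1}$$
For $x\le\rho$ this follows from (c). For $x>\rho$, subtract from (c) the weight added in Step 2, which is at least $(1-\rho)(x^2-\rho^2)\theta N-O(\rho^2\theta N)$.

*Step 3: colours.* For $c\in C$ put $j=M-c\ge\delta N$. Spread $\beta'(c)$ evenly over the admissible pairs $(p,p+c)$ with $p\in P\cap[j/3,2j/3]$. There are at least $j/4$ of them.

Row $p$ receives weight only when $3p/2\le j\le3p$. By (1) with $x=\min(1,3p/N)$, it receives $O(\rho\theta)$. The same holds for column $\ell$, because $M-\ell\in[j/3,2j/3]$.

All colour sums, and all row sums outside $P$, are now correct. The other row and column errors are $O(\rho\theta)$. The row errors sum to zero, as do the column errors. We correct them by moving weight between good pairs of the same colour.

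*Step 4: parity.* Consider moves from $(p,\ell)$ to $(p+1,\ell+1)$, where $p$ is even and both pairs are good. There are at least $N^2/5$ such moves for each parity of $\ell$. A unit move changes the total weights of the odd rows and the odd columns by $(1,1)$ or $(1,-1)$, according to that parity. Spread suitable signed amounts $O(\rho\theta N)$ evenly over the two kinds of move. This makes the errors sum to zero on each parity class of rows and of columns. Individual errors remain $O(\rho\theta)$.

*Step 5: reflections.* Join columns $x,y$ of equal parity if $(\frac{x+y}2,x)$ and $(\frac{x+y}2,y)$ are good. Moving weight between these pairs changes only the two column sums. Each column is joined to all but $O(\rho^2N)$ columns of its parity class $A'$. So any two columns in $A'$ have at least $N/4$ common neighbours.

Let $e(x)$ be the signed deficit of column $x$. For every ordered pair of distinct $x,y\in A'$, transfer $e(x)/|A'|$ from $y$ to $x$, evenly along the two-step paths. This corrects all columns. Correct the rows in the same way, using the pairs $(p,\frac{p+p'}2)$ and $(p',\frac{p+p'}2)$.

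Steps 4 and 5 change each good pair by $O(\rho\theta/N)$, so all weights remain nonnegative if $\rho$ is small. Finally, weights in a row outside $P$ are at most $10\pi(p)/N$, and all others are $O_{\theta,\delta_0}(1/N)$. ∎

## 4. Using the largest differences

Suppose Theorem 1 fails for some $\varepsilon$, and take a sequence of counterexamples $T$ with $n\to\infty$. Root $T$ at a non-leaf. Choose one leaf at each support vertex, and call the resulting disjoint pendant edges *twigs*.

Edge differences are called *colours*. Labels and colours are regarded as different objects, and both are called *elements*. A *partial labelling* is injective and gives distinct colours to the edges with both ends labelled.

We often extend a partial labelling greedily. If a vertex has at most six labelled neighbours, then $b$ forbidden elements exclude at most $13b$ labels for it. Requiring its new colours to be distinct excludes at most $15$ more.

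Call a vertex set *closed* if it is closed under lowest common ancestors. We use three facts.

- A vertex outside a closed set has at most one child in it, and hence at most two neighbours in it.
- Any vertex $v$ can be added to a closed set $Z$ after adding at most one other vertex, with the set closed after each addition. That vertex is the deepest of the $\operatorname{lca}(v,z)$, $z\in Z$.
- For $t\ge1$, some closed set of size at most $2(n+1)/t$ leaves only components of order less than $t$. To find it, repeatedly choose a deepest vertex whose remaining subtree has at least $t$ vertices, and remove that subtree. Then take the closure of the chosen vertices.

A set of integers is *$K$-separated* if any two of its members differ by at least $K$.

**Lemma 5.** *Fix an integer $K\ge100$ and put $\lambda=1/K$. Along a subsequence there are vertex sets $H,Q,X$ with $H\subseteq X\subseteq H\cup Q$, a partial labelling $\phi:X\to[0,n]$, an even integer $a_*$, and integers $M,N$ with $M-N=\Omega(n)$, such that:*

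1. *$|H|=o(n)$ and $\phi(H)\subseteq[a_*,a_*+o(n)]$.*
2. *The components of $T-H$ have order at most $\sqrt n$. The set $Q$ is a union of these components, and $|Q|\le\lambda n$.*
3. *The unused labels are $[a_*,a_*+M]$ minus a $K$-separated set and $o(n)$ other labels. The unused colours are $[1,N]$ minus $o(n)$ colours.*
4. *Every vertex outside $X$ has at most two neighbours in $X$, and only $o(n)$ have two.*
5. *If all vertices of even degree lie in $X$, then their labels have even sum.*

*Proof.* Take a closed set $H_0$ of size $O(\sqrt n)$ leaving components of order at most $\sqrt n$. Some union $Q_0$ of these components has size at most $\lambda n$ and contains $\Omega(n)$ twigs.

We will choose a closed set $H\supseteq H_0$, whose members we call *hubs*, and put $Q=Q_0\setminus H$. All hubs will get even labels. If some non-hub has even degree, we fix one, $v_0$, and keep it out of $X$. This gives (5).

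Put $L=1000K$. The *depth* of a colour $c$ is $n-c$. Thus an edge between a small label $a$ and a large label $n-b$ has depth $a+b$.

**Case 1.** *Along a subsequence, some set $Z$ of size $o(n)$ contains the parents of $\Omega(n)$ non-leaves of $T$ lying in $Q_0$.*

Let $H$ be the closure of $H_0\cup Z$. Let $U$ be the set of these non-leaves, and choose a child $u'$ of each $u\in U$. Discard $u$ if $u$ or $u'$ is a hub, the parent of a hub, or $v_0$. Then discard the children of any hub with fewer than $L$ children in $U$. We have discarded $o(n)$ vertices, so $B:=|U|=\Omega(n)$. Call the parents of vertices in $U$ *centres*.

List the hubs as $h_0,h_1,\dots$ with every initial segment closed, adding the centres first, each preceded by at most one other vertex. Label the centre $h_0$ by $0$. Each later $h_k$ has at most two earlier neighbours and at most $5k$ forbidden labels, so it can be given an even label at most $12k$. The labels $0=a_0<a_1<\cdots$ of the centres then satisfy $a_i\le24i$.

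Give $U$ the labels $n,n-1,\dots,n-B+1$, in increasing order of the parents' labels. The edges from $U$ to the centres have strictly increasing depths, all below $B+o(n)$. Put $q=\lfloor B/L\rfloor$, and let $j_1<\dots<j_q$ be the missing depths in $[0,B+q)$.

If $a_{i-1}<t\le a_i$, then $j_t$ exceeds the depths of all these edges at the first $i$ centres, so $j_t\ge Li$. If $t$ exceeds every $a_i$, then $j_t\ge B$. In both cases $j_t\ge Lt/24\ge40Kt$.

For $t=1,\dots,q$, choose $\ell\equiv1\pmod{2K}$ in $[j_t/2,j_t]$ such that $\ell$ and $b=j_t-\ell$ each differ from their earlier values. There are at least $10t-1$ candidates, and at most $2(t-1)$ are excluded. Since $b<B$, some $u\in U$ has label $n-b$. Give $u'$ the label $\ell$. This uses depth $j_t$.

Let $X$ be the set of labelled vertices. Its only other edges lie inside $H$ and have colours $o(n)$. If a vertex outside $X$ has a child in $X$, that child is a hub, which gives (4). Take $a_*=0$, $M=n-B$ and $N=M-q$.

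**Case 2.** Otherwise, put $H=H_0$. Along every subsequence we have:

$(*)$ If $|Z|=o(n)$, then only $o(n)$ non-leaves in $Q$ have their parent in $Z$.

*Finding paths.* Call $v\in Q$ *branching* if it has at least two children in $Q$. Let $h(v)$ be the largest number of branching vertices on a downward path in $T[Q]$ starting at $v$. Let $B_k$ be the set of branching vertices with $h(v)\ge k$.

We claim that $|B_k|=\Omega(n)$ for each fixed $k\ge1$. Otherwise take the least failing $k$ and a subsequence with $|B_k|=o(n)$. By $(*)$, only $o(n)$ components of $T[Q\setminus B_k]$ have a non-leaf as their top vertex. If $k=1$, each component contains at most one twig, although $\Omega(n)$ twigs survive. If $k>1$, each component contains at most one vertex of $B_{k-1}$, since the lowest common ancestor of two would lie in $B_k$. Both cases give a contradiction.

Take $k=10L$. Join each vertex with a child in $Q$ to such a child maximising $h$. This partitions $Q$ into downward paths, and every vertex of $B_k$ lies on a path with at least $k$ branching vertices. Cutting these gives $\Omega(n)$ disjoint paths with $k$ branching vertices each. At least half of them have bounded length.

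Choose the better half of each path and the better parity class within it, and delete end vertices if necessary. By pigeonhole we obtain $\Omega(n)$ paths $x_1y_1\dots x_ry_r$, for a common constant $r$, each with $L$ branching vertices among $y_1,\dots,y_{\lfloor r/2\rfloor}$. Call these vertices *live*. For each, choose a child in $Q$ off its path, called its *tip*. A path with its tips is a *unit*. Every vertex lies in at most two units.

Discard the units that contain $v_0$ or lie within distance two of $H$. In the latter case, the unit contains the parent or grandparent of a hub, or its top is a child, grandchild or sibling of a hub. By $(*)$, applied twice for grandchildren, we discard $o(n)$ units.

By $(*)$ again, the remaining tops have $\Omega(n)$ distinct parents. Keep one unit for each parent. If two units are now within distance two, then one contains the top of the other, or that top's parent or grandparent. These conflicts form a digraph of out-degree at most $6$. So we can keep $\Omega(n)$ units at pairwise distance at least three. This ensures (4).

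*Labelling the paths.* Concatenate their vertex sequences as $x_1,y_1,\dots,x_B,y_B$, where $B=\Omega(n)$. Give $y_i$ the label $n-i+1$, and give $x_1$ the label $a_1=0$.

In round $i$, for $1\le i<B$, give $x_{i+1}$ the smallest unused label $a_{i+1}$. The edge $x_iy_i$ has depth $a_i+i-1$. Call the depths in $(a_i+i-1,\ a_{i+1}+i-1]$ *missing*, except for the depth of the edge $y_ix_{i+1}$ when $r\nmid i$. In a final round $B$, call the $q=B/r$ depths following $a_B+B-1$ missing.

For each missing depth $j$ in round $i$, choose a live $y_b$ with $b\le i/2$ whose tip is unlabelled. Give that tip the label $j-b+1$, choosing $b$ so that the tip labels remain $K$-separated.

We check inductively that this is possible. No depth is missing before round $r$. Separation gives $a_{i+1}\le a_i+2$. A tip labelled in round $i$ has label at least $a_i+i/2+1$. It therefore lies beyond the current label of the sequence $(a_i)$, and that sequence does not skip it before round $5i/4$.

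Before the final round, each missing depth comes from the end of a path or from a skipped tip. So their number $f(i)$ up to round $i<B$ satisfies
$$f(i)\le i/r+f(\lfloor4i/5\rfloor),\qquad\text{whence}\qquad f(i)\le5i/r.$$
Including the final round, at most $6i/r$ tips are needed by round $i$. Each earlier tip excludes at most $2K$ choices of $b$. For $i\ge r$, the number of live $y_b$ with $b\le i/2$ is at least $Li/(4r)>12Ki/r$. So a choice exists.

All labels up to $a_B$ are now used, and the used depths are exactly $0,\dots,a_B+B+q-1$. Let $a_*\in\{a_B,a_B+1\}$ be even, and put $M=n-B-a_*$ and $N=n-a_B-B-q$. Finally, label the hubs greedily from the root down, with even labels in $[a_*,a_*+o(n)]$. ∎

## 5. Targets and a skeleton

Take $\gamma$ from Lemma 4. Choose $\theta\ll\gamma,\varepsilon$, then $\lambda=1/K\ll\theta$, and apply Lemma 5. Write $M=(1+\delta)N$. Since $N\ge n-|X|$, we have $N=(1-O(\lambda))n$ and $\delta_0\le\delta=O(\lambda)$ for some constant $\delta_0>0$. Choose
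$$\xi\ll\zeta\ll\sigma\ll\delta_0,\qquad\text{and put}\qquad \eta=\gamma\theta/100,\quad w=\lfloor\sigma N\rfloor.$$

Subtract $a_*$ from all labels. The full label range is now $[-a_*,n-a_*]$, and the unused labels lie in $[0,M]$. As $a_*$ is even,
$$\text{the sum of all labels and all colours is even.}\tag{2}$$

Take a closed set $S_0$ of size at most $\zeta n$ leaving components of order at most $3/\zeta$. Put $S=X\cup S_0$, and call the components of $T-S$ *pieces*. Every vertex outside $S$ has at most four neighbours in $S$.

In Sections 5 and 6 we use or reserve only $O(\zeta n)$ further elements. So the following holds throughout.

**(D)** All but $O(\zeta n)$ colours in $[1,N]$ are available. In every interval of $[0,M]$ of length at least $\sigma^2N$, all but an $O(\lambda)$ fraction of the labels are available.

### Targets

Choose at least $\varepsilon n/3$ twigs that avoid $Q\cup S$ and have pairwise non-adjacent support vertices. Call $\lfloor\theta N\rfloor$ of them *free* and the others *tilted*. Let $T^-$ be $T$ without the leaves of the free twigs.

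We give each $v\in V(T^-)\setminus X$ a random target $z_v\in[0,1]$. Vertices in $Q$ get independent uniform targets in $[0.4,0.6]$. For each other component of $T-H$, choose an independent uniform $y\in[0,1]$, and give its two bipartition classes the targets $y$ and $1-y$. Regard hubs as having target $0$. Outside $Q\cup H$, every target is uniform on $[0,1]$, and so is the target difference of every incident edge.

We now modify each tilted twig, with support vertex $p$ and leaf $\ell$. Let $y$ be the original target of $p$, and put $s=2y-1$. We use the following fact: if $u$ is uniform on $[0,1]$ and $\tau$ is small, then $u+\tau u(1-u)$ has density
$$1+\tau(2x-1)+O(\tau^2)\qquad(0\le x\le1).\tag{3}$$

- **If $p$ has no hub neighbour,** add $\tau s(1-|s|)$ to both $z_p$ and $z_\ell$. Their densities become $1\pm2\tau(2|2x-1|-1)+O(\tau^2)$, with opposite signs. The twig's difference is unchanged. Each of the other $m_p:=\deg p-1$ edges at $p$ has difference $|s|+\tau|s|(1-|s|)$, with density (3).
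- **If $p$ has $m_p\ge1$ hub neighbours,** set $z_p=y+\tau y(1-y)$ and $z_\ell=1-z_p$. Their densities become $1\pm\tau(2x-1)+O(\tau^2)$, with opposite signs. The $m_p$ hub edges have density (3). Every other edge at $p$ has difference $|2Y-1|$, where $Y=y+\tau'y(1-y)$ with $\tau'\in\{\tau,\tau/2\}$. This has density $1+O(\tau^2)$, because the linear terms cancel on folding.

In both cases the two vertex densities sum to $2+O(\tau^2)$, and $m_p\ge1$ edges acquire density (3). Choose $\tau$ so that
$$\tau\sum_pm_p=(1-\gamma/2)\theta N.$$
Then $\tau=O(\theta)$. Up to an error $O(\theta^2+\lambda)$, the sum of the edge densities, divided by $N$, is
$$1-\theta+(1-\gamma/2)\theta(2x-1)=1-g(x),$$
where
$$g(x)=2\theta(1-x)+\tfrac12\gamma\theta(2x-1)\ge\tfrac12\gamma\theta.\tag{4}$$

Define base points $b_v=w+\lfloor(N-2w)z_v\rfloor$ for $v\notin X$, and $b_v=\phi(v)$ for $v\in X$. The *value* of a vertex $v$ is $b_v/N$, and that of an edge $uv$ is $|b_u-b_v|/N$. Consider these four classes.

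| Class | Profile $f$ |
|---|---|
| vertices of $T^-$ outside $S$ | $1-\theta$ |
| support vertices of free twigs | $\theta$ |
| edges of $T^-$ with exactly one end in $S$ | $f_1$ |
| edges of $T^-$ with no end in $S$ | $f_2$ |

**Claim 6.** *There are linear functions $f_1,f_2$ of absolutely bounded slope with $f_1+f_2=1-g$, and a choice of targets, such that the following holds for each class, uniformly over intervals $I\subseteq[0,1]$. The number of members with value in $I$ is at most $N\int_I(f+\eta)+o(n)$. If $I\subseteq[2\sigma,1-2\sigma]$, it is at least $N\int_I(f-\eta)-o(n)$.*

*Proof.* Sum the densities above over each class. The $O(\lambda n)$ members meeting $Q$ have bounded densities and values at most $0.7$. Passing from targets to base points increases the other densities by at most $O(\sigma)$, and changes them by $O(\sigma)$ on $[2\sigma,1-2\sigma]$. Rounding and the hub labels shift values by $o(1)$. Since $O(\theta^2+\lambda+\sigma)<\eta$, the bounds hold in expectation.

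Different components of $T-H$ contribute independently, and each contributes $o(n)$ members. So each count has variance $o(n^2)$. Apply Chebyshev's inequality to the intervals of a sufficiently slowly refining grid. ∎

### Labelling the skeleton

Fix these targets. Label $S\setminus X$ from the root down. Give each $v$ a uniformly random label within $\sigma^2N$ of $b_v$, subject to keeping a partial labelling. If $v$ has even degree, also choose the parity so that the labels of the even-degree vertices labelled so far have even sum.

Each $v$ has at most three labelled neighbours, and its possible new colours are at most $N$. By (D) it has $\Omega(n)$ choices. Together with Lemma 5(5), we obtain:

**(S1)** If all even-degree vertices lie in $S$, their labels have even sum.

If some even-degree vertex lies outside $S$, fix one and call it $v_*$.

Call two vertices of $S$ *linked* if they have a common neighbour outside $S$. There are $O(n)$ linked pairs, and only $o(n)$ lie inside $X$. Two distinct linked pairs, neither inside $X$, have the same absolute label difference with probability $O(1/n)$. Indeed, their last labelled vertex has at most two labels causing this. Fix an outcome with $O(n)$ such coincidences. Then:

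**(S2)** Uniformly in $d$, only $o(n)$ linked pairs have absolute label difference $d$.

## 6. The absorber

Choose at least $\varepsilon\zeta n/10$ twigs outside $Q\cup S$, lying in distinct pieces and avoiding the piece of $v_*$. Call them *candidates*. The support vertex of a candidate has at most four labelled neighbours, all with labels in $[0,N]$.

To *open a port* at $x\in[0,N]$, give the label $x$ to the support vertex of a new candidate, leaving its leaf unlabelled. This uses $x$ and the *attached colours* $|x-a|$, where $a$ ranges over the labels of its labelled neighbours. The position $x$ is *legal* if these elements are distinct, unused and unreserved.

A *triple* consists of a port $p$, a label $\ell$ and the colour $|p-\ell|$. It describes a way of labelling the port's leaf.

### A reserve and spare ports

Put each unused label, and each unused colour at most $0.7N$, into a set $R$ independently with probability $\xi$. Reserve these elements. Split $R$ into four *classes*: even labels, odd labels, even colours and odd colours. A position *serves* an element $e$ if a port there would form a triple with $e$ and an element of $R$.

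With high probability, each class has size between $\xi N/4$ and $\xi N$, and the following hold.

**(R1)** Given a parity and at most five distinct labels from the full range, at least $\xi^6N/20$ labels in $R$ have that parity and have distances to the given labels that are distinct colours in $R$.

**(R2)** Given a candidate, a parity and an unused element $e$, at least $\xi\delta N/10$ legal positions of that parity serve $e$.

For (R1), and for (R2) when $e$ is a label, consider $x\in[0.4N,0.6N]$. When $e$ is a colour, consider $x\in[0,\delta N]$ and the label $x+e$. By (D), all but an $O(\lambda)$ fraction of these $x$ of the given parity succeed with probability at least $\xi^6$ in (R1), and at least $\xi(1-\xi)^5$ in (R2). Each element affects each count by a bounded amount. McDiarmid's inequality and a union bound give both statements.

Fix such an $R$, and put $m=2\lfloor\xi^7N\rfloor$. Open $m$ *spare ports*, half even and half odd, each at a uniformly random legal position of its parity. Earlier openings exclude only $O(m)$ positions. By (R2), each port serves any given $e$ with conditional probability at least $\xi\delta/20$. By Chernoff's bound we can arrange:

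**(R3)** Every unused element is served by $\Omega(n)$ spare ports.

### Selectors

A *selector* for elements $e_1,\dots,e_k$ consists of ports and private elements which, together with any one $e_i$, can be partitioned into triples. We build selectors from two kinds of link.

- A *label link* between labels $x,y$ of equal parity consists of the port $(x+y)/2$ and the colour $|x-y|/2$. It forms a triple with either $x$ or $y$.
- A *port link* between ports $x,y$ of equal parity consists of the label $(x+y)/2$ and the colour $|x-y|/2$. It forms a triple with either port.

A tree of links can cover all its nodes except any prescribed one: each link covers its end farther from that node.

*For labels $e_1,\dots,e_k$ of equal parity,* take private labels $u_1,\dots,u_k$ of that parity, a colour $c$, and ports $u_i+c$. Add label links between $e_i$ and $u_i$, and port links between $u_i+c$ and $u_{i+1}+c$.

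To cover $e_i$, use the triple $(u_i+c,u_i,c)$. The $i$th label link covers $e_i$, and the other label links cover their $u_j$. The port links cover the remaining ports $u_j+c$.

*For colours $e_1,\dots,e_k\le0.7N$ of equal parity,* take an even port $p$, private labels $p+e_i$, and private labels $u_i$ of the same parity as the $e_i$. Add label links between $p+e_i$ and $u_i$, and between $u_i$ and $u_{i+1}$.

To cover $e_i$, use the triple $(p,p+e_i,e_i)$. The tree of links covers all other private labels.

**Claim 7.** *Suppose (D) holds, $k\le100$, and the $e_i$ are distinct reserved elements as above. Then the selector can be built with all its port positions, attached colours and private elements distinct, unused and unreserved.*

*Proof.* Assign new candidates to its ports. Choose the $u_i\in[0.4N,0.6N]$, and $c$ or $p$ in $[1,0.2N]$, independently and uniformly subject to the parity conditions. All new labels, including port positions, lie in $[0,N]$, and all new colours are at most $N$.

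Each new label is a nonconstant affine function of the parameters, and no two of these functions are identical. Up to sign, the new colours in the two constructions are, respectively,
$$c,\quad\frac{u_i-e_i}2,\quad\frac{u_i-u_{i+1}}2,\quad u_i+c-a,\quad\frac{u_i+e_i}2-a,$$
and
$$\frac{p+e_i-u_i}2,\quad\frac{u_i-u_{i+1}}2,\quad p-a,\quad\frac{p+e_i+u_i}2-a,\quad\frac{u_i+u_{i+1}}2-a.$$
Here $a$ ranges over the neighbouring labels of the relevant port. These functions are nonconstant, and no two in one list agree up to sign. In the first list this uses $a\ne e_i$, which holds because $e_i$ is unused.

So an internal coincidence or a zero colour has probability $O(1/n)$. The number of functions is absolutely bounded, so by (D) the probability of meeting an unavailable element is $O(\lambda)$. Some choice therefore works. ∎

For each class $Z$ of $R$, take a $(|Z|,m/2)$-template. Realise its set $Y$ by newly reserved elements of the same kind and parity, with colours at most $0.7N$. For each vertex of $\mathcal X$, build a selector for its neighbourhood and reserve the private elements. This takes $O(\xi n)$ candidates and elements. The template property gives:

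**(A)** If any $m/2$ elements are removed from each class of $R$, then the remaining reserved elements and the selector ports can be partitioned into triples.

Finally, in each piece containing a port, label all remaining vertices except the port's leaf. Do this greedily from the top down, with labels in $[0.4N,0.6N]$, avoiding reserved elements. Each vertex has at most six labelled neighbours, and only $O(\xi n/\zeta)$ elements are used.

## 7. Labelling almost all remaining pieces

Call the pieces without ports *active*. Let $A$ and $C$ be the labels and colours that are neither used nor reserved. By (A), the number of reserved labels and the number of reserved colours both equal the number of ports. Hence $|A|$ is the number of vertices in active pieces, and $|C|$ is the number of edges meeting them.

For each active piece separately, run the following experiment. Go through its vertices other than free leaves, from the top down. Give $v$ a uniformly random label in $A\cap[b_v-w,b_v+w]$ whose distances to its at most five labelled neighbours lie in $C$. We allow repeated elements for now. By (D), each label has conditional probability at most $(1+O(\lambda))/(2w)$.

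Sum over all these experiments. Let $1-\alpha(x)$ be the expected number of uses of a label $x\in A$, and let $1-\beta(c)$ be the same for a colour $c\in C$. Let $\pi(x)$ be the expected number of support vertices of free twigs labelled $x$. Each of $\alpha,\beta,\pi$ sums to the number of free leaves in active pieces. We check the other hypotheses of Lemma 4.

**Condition (a).** A vertex can receive $x$ only if $|b_v-x|\le w$. Claim 6 gives
$$1-\alpha(x)\le1-\theta+2\eta,\qquad\pi(x)\le\theta+2\eta.$$

For an edge $uv$, put $d=|b_u-b_v|$. If $u\in S$, its probability of receiving colour $c$ is at most
$$\frac{1+O(\lambda)}{2w}\sum_{\pm}\mathbf 1\big[\,|d\pm c|\le w+\sigma^2N\,\big].$$
If neither end is in $S$, the probability is at most
$$\frac{1+O(\lambda)}{(2w)^2}\sum_{i=-w}^{w}\sum_\pm\mathbf 1\big[\,|d+i\pm c|\le w\,\big].$$
In either case, with $i$ fixed in the second, the conditions restrict $d\ge0$ to at most two intervals. These lie within $3w$ of $c$ and have total length at most $(1+O(\sigma))2w$. Summing with Claim 6 gives
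$$1-\beta(c)\le f_1(c/N)+f_2(c/N)+3\eta.$$
Thus $\beta(c)\ge g(c/N)-3\eta$. By (4), $\beta$ is nonnegative and satisfies (a).

**Condition (b).** The bounds on $A$ and $C$ follow from (D). For $I\subseteq[0,N]$ with $|I|\ge\delta N/4$, count the support vertices of free twigs whose windows $[b_v-w,b_v+w]$ lie inside $I$. Claim 6 gives
$$\sum_{p\in I\cap A}\pi(p)\ge(\theta-\eta)|I|-O(\sigma N)\ge(1-\gamma)\theta|I|.$$
Here and in the next estimate, the inactive pieces are included in the error $O(\sigma N)$.

**Condition (c).** An edge of value at least $1-x+2\sigma$ always receives a colour at least $(1-x)N$. So for $x\ge\delta$, Claim 6 and (4) give
$$\sum_{c\ge(1-x)N}\beta(c)\le N\int_{1-x}^1(g+2\eta)+O(\sigma N)\le(x+\gamma)x\theta N.$$

Let $W$ be given by Lemma 4. Complete each experiment as follows. If the support vertex of a free twig has label $p$, give its leaf the label $\ell$ with probability $W(p,\ell)/\pi(p)$, independently of the other leaves. Now every element of $A$ and $C$ is used exactly once in expectation.

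Every conditional point probability in an experiment is $O(1/n)$. Hence a nontrivial affine equation in its labels holds with probability $O(1/n)$. Two equations with independent linear parts hold with probability $O(1/n^2)$. In particular, an experiment repeats an element with probability $O(1/n)$.

Form a hypergraph whose vertices are the active pieces and the elements of $A$ and $C$. Each outcome without repetition gives a hyperedge, consisting of the piece and the elements it uses. Weight it by its probability, adding the weights of identical hyperedges. This is a fractional matching with hyperedges of bounded size. Its total weight is the number of active pieces minus $O(1)$.

Two pieces have codegree zero. A piece and an element have codegree $O(1/n)$, as do two labels.

For two colours $c,c'$, the pairs of tree edges with independent linear parts contribute $O(1/n)$ in total. The only other pairs are $vs,vs'$ with $s,s'\in S$. Such a pair can receive $c,c'$ only if $|\phi(s)-\phi(s')|\in\{c+c',|c-c'|\}$. By (S2) there are $o(n)$ such pairs, each contributing $O(1/n)$.

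Lemma 3 therefore applies. It extends our partial labelling to all but $o(n)$ active pieces, using only elements of $A$ and $C$. Only $o(n)$ of those elements remain unused.

## 8. Completing the labelling

If $v_*$ exists and its piece has been labelled, erase that piece's labels.

**Leftover pieces.** Label the $o(n)$ remaining vertices of active pieces from the top down, using only elements of $R$. This is possible by (R1), with any prescribed parities. By (S1), or by choosing the parity of the last even-degree vertex, we ensure that
$$\sum_{\deg v\text{ even}}\phi(v)\equiv0\pmod2.\tag{5}$$
Only the leaves at ports are now unlabelled.

**Leftover elements.** Cover each of the $o(n)$ unused elements of $A$ and $C$ by a triple containing a new spare port and a new element of $R$. This is possible by (R3), because each element of $R$ already used excludes at most two ports.

**Remaining spare ports.** Let $m_0$ even and $m_1$ odd spare ports remain. Define the *demand* of a class of $R$ to be $m/2$ minus the number of its elements already used. The four demands, and $m_0$ and $m_1$, are all $m/2-o(n)$.

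All unused elements are now reserved. The numbers of unused labels and unused colours both equal the number of unlabelled leaves. Hence the two label demands sum to $m_0+m_1$, as do the two colour demands. Let $d_L$ and $d_C$ be the demands for odd labels and odd colours. We claim that
$$d_L+d_C+m_1\equiv0\pmod2.\tag{6}$$

To see this, temporarily set aside unused labels $L'$ and colours $C'$ in $R$ meeting the four demands. Label the leaves at all selector ports using (A). The unused elements are then exactly $L'$ and $C'$. Modulo $2$, the used colours sum to
$$\sum_{v\text{ labelled}}\deg(v)\phi(v)-m_1.$$
By (5), the used labels and used colours together therefore sum to $m_1$ modulo $2$. The unused ones sum to $d_L+d_C$ modulo $2$. Now (2) gives (6). Undo this temporary step.

By (6), the numbers
$$t_0=\frac{d_L+d_C-m_1}2,\qquad t_1=\frac{d_L-d_C+m_1}2$$
are integers, and both equal $m/4+o(n)$. Give odd labels to the leaves at $t_0$ of the remaining even spare ports and $t_1$ of the remaining odd ones. Give even labels to the leaves at the others. By (R1), this can be done greedily with all labels and colours in $R$, since $m\le2\xi^7N\ll\xi^6N$.

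This step uses $t_0+t_1=d_L$ odd labels and $t_0+m_1-t_1=d_C$ odd colours. So exactly $m/2$ elements of each class of $R$ have now been used.

By (A), the leaves at the selector ports can be labelled using exactly the remaining elements. Adding $a_*$ back to all labels gives a graceful labelling of $T$. This contradicts the choice of $T$ and proves Theorem 1. ∎
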